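# Descent for rational points beyond solvable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harpaz and Wittenberg proved a descent theorem for the Brauer–Manin set along rationally connected torsors under finite supersolvable groups, and Demeio extended it to solvable groups. We prove it, over every number field, for groups built from solvable groups, $S_5$, and the icosahedral and Klein forms of $A_5$ and $\mathrm{PSL}_2(\mathbf F_7)$. The proof rests on a fibration theorem over $\mathbf P^1$ that was previously available only over $\mathbf Q$. We also show that every finite group which is a product of symmetric groups modulo a solvable normal subgroup is a Galois group over every number field.

## 1. Introduction

Let $k$ be a number field. For a smooth geometrically irreducible $k$-variety $X$, put
$$\mathrm{BM}(X)=X(k_\Omega)^{\mathrm{Br}_{\rm nr}(X)}\subset\prod_vX(k_v).$$
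A variety is called rationally connected if its smooth proper models over $\bar k$ are. Colliot-Thélène's conjecture predicts that $X(k)$ is then dense in $\mathrm{BM}(X)$.

Following [HW24], a *finite descent type* on $X$ is an irreducible finite étale $X_{\bar k}$-scheme $\bar Y$ that is Galois over $X$. It gives an extension
$$1\to\bar G\to\Pi\to\mathrm{Gal}(\bar k/k)\to1,\qquad \bar G=\mathrm{Aut}(\bar Y/X_{\bar k}),\quad\Pi=\mathrm{Aut}(\bar Y/X).$$
A *torsor of type $\bar Y$* is a morphism $f:Y\to X$ with $Y_{\bar k}\simeq\bar Y$ over $X_{\bar k}$. The descent statement is
$$\mathrm{BM}(X)=\overline{\bigcup_{f:Y\to X\text{ of type }\bar Y}f(\mathrm{BM}(Y))}.\tag{D}$$

### Previous results

Assume that $\bar Y$ is rationally connected.

* Harpaz and Wittenberg [HW24] proved (D) when $\bar G$, with its outer Galois action, is supersolvable.
* Linh [Li] proved the analogue for connected linear groups, and reduced Wittenberg's general descent conjecture to finite groups.
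* Demeio [De] proved (D) for all solvable $\bar G$.

To my knowledge, (D) was not known in this generality for any non-solvable finite group. The non-solvable examples in [HW24, §4] and [BN] concern weak approximation on homogeneous spaces. They do not descend along an arbitrary non-solvable torsor.

### New results

Call $\bar G$ **admissible** if there is a chain $1=G_0\subset\dots\subset G_m=\bar G$ of normal subgroups of $\Pi$ in which each quotient $H=G_i/G_{i-1}$ is one of the following:

* **(a)** a solvable group;
* **(b)** $S_5$;
* **(c)** $A_5$, with $\Pi\to\mathrm{Out}(H)=\mathbf Z/2$ equal to the character of $k(\sqrt5)/k$;
* **(d)** $\mathrm{PSL}_2(\mathbf F_7)$, with $\Pi\to\mathrm{Out}(H)=\mathbf Z/2$ equal to the character of $k(\sqrt{-7})/k$.

The character is trivial when the square root lies in $k$. Admissibility depends only on $\bar G$ and its outer Galois action.

**Theorem A.** *Over every number field, (D) holds for every rationally connected finite descent type with admissible group.*

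**Corollary.** *Colliot-Thélène's conjecture holds for every homogeneous space of a connected linear group whose geometric stabiliser has admissible component group.*

As explained in [HW24, §4.1.5], this solves the Grunwald problem, away from the primes dividing the group order, for constant admissible groups. Over every $k$, these include all extensions $1\to N\to E\to S_5\to1$ with $N$ solvable, split or not, such as $\mathrm{GL}_2(\mathbf Z/5^m)$. They also include $\mathrm{SL}_2(\mathbf Z/5^m)$ if $\sqrt5\in k$, and $\mathrm{SL}_2(\mathbf Z/7^m)$ and $\mathrm{GL}_3(\mathbf Z/2^m)$ if $\sqrt{-7}\in k$.

The arithmetic input is the following.

**Theorem B.** *Let $Z$ be a smooth projective irreducible variety over a number field $k$, and let $f:Z\to\mathbf P^1$ have rationally connected generic fibre. Suppose that $f$ is smooth over the complement $U$ of finitely many rational points. Then $\bigcup_{c\in U(k)}\mathrm{BM}(Z_c)$ is dense in $\mathrm{BM}(Z)$.*

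For $k=\mathbf Q$, this is contained in [HW16], which relies on work of Matthiesen. For general $k$, earlier results restrict either the number of non-split fibres [HWW] or the fields that split them [Kai].

**Theorem C.** *Let $E$ be a finite group with a solvable normal subgroup $N$, and put $G=E/N$.*

1. *If $G$ is a product of symmetric groups, then $E$ is a Galois group over every number field.*
2. *For arbitrary $G$, there is a number field $k_G$, depending only on $G$, such that $E$ is a Galois group over every number field containing $k_G$.*

The plan is as follows. Section 2 finds values of linear forms all of whose prime factors outside a fixed set split in a given extension. Section 3 deduces Theorem B. Sections 4 and 5 show that, for the groups (b)–(d), the generic torsor lies in a family of covers of $\mathbf P^1$ with rational branch points, so that Theorem B applies. Section 6 concludes.

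We use two recent preprints: [Kai] in §2, and [De] for the solvable factors. We do not treat other simple factors, or other outer actions in (c) and (d).

Two standard facts are used freely. First, $\mathrm{BM}$ is functorial. Second, if $X$ is rationally connected, then $\mathrm{BM}(X)$ is open in $X(k_\Omega)$, so $\mathrm{BM}(X^0)$ is dense in $\mathrm{BM}(X)$ for every dense open $X^0\subset X$.

## 2. Linear forms and split primes

Notation in this section is local to it. Let $\mathcal O$ be the ring of integers of $k$. Let $L/k$ be a finite Galois extension containing the Hilbert class field, and let $L_0$ be its maximal abelian subextension. Write $\mathrm{rec}_v:k_v^*\to\mathrm{Gal}(L_0/k)$ for the local reciprocity maps.

**Proposition 2.1.** *Let $\ell_1,\dots,\ell_r$, with $r\ge3$, be pairwise non-proportional binary linear forms over $\mathcal O$. Let $S$ be a finite set of places containing the archimedean places, those ramified in $L$, those of norm $<r$, and those modulo which some $\ell_i$ is zero. For $v\in S$, let $x_v\in k_v^2$ satisfy $\ell_i(x_v)\neq0$ for all $i$. Assume that*
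$$\prod_{v\in S}\mathrm{rec}_v(\ell_i(x_v))=1\qquad(1\le i\le r).\tag{1}$$
*Then there is $x\in\mathcal O_S^2$, with $[x]\in\mathbf P^1(k)$ arbitrarily close to $[x_v]$ for $v\in S$, such that every prime outside $S$ dividing $\prod_i\ell_i(x)$ splits completely in $L$.*

We shall make each $\ell_i(x)$ a product of two split primes, up to $S$-units. The product structure supplies the required uniformity. This use of bilinear sums goes back to Vinogradov and, for nilsequences, to Green–Tao and Frantzikinakis–Host.

### 2.1. Tools

Put $n=[k:\mathbf Q]$. Identify $\mathcal O$ with $\mathbf Z^n$ and $k_\infty$ with $\mathbf R^n$, using a basis whose first element is $1$. A *box* is a product of bounded intervals, and $[X]=\mathcal O\cap[-X,X]^n$. The symbol $\mathbb E$ denotes an average, and $\mathrm N$ the absolute norm.

Put $\Lambda(y)=(\mathrm{res}_{s=1}\zeta_k)\log\mathrm Ny$ if $y\mathcal O$ is a nonzero prime ideal, and $\Lambda(y)=0$ otherwise. For $W=w!$, put
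$$c_W=|(\mathcal O/W)^*|/W^n,\qquad\Lambda_W(y)=c_W^{-1}1_{(y,W)=1}.$$
For finitely supported $f:\mathcal O\to\mathbf R$, define the Gowers norm by
$$\|f\|_{s,X}^{2^s}=X^{-n(s+1)}\sum_{x\in\mathcal O,\ h\in\mathcal O^s}\ \prod_{\omega\in\{0,1\}^s}f(x+\omega\cdot h).$$

A *nilsequence of type* $(\mathcal G/\Gamma,\Phi,d)$ is a function $\phi(x)=\Phi(g(x)\Gamma)$. Here $\mathcal G$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice, $\Phi$ is a real Lipschitz function, and $g:\mathbf R^n\to\mathcal G$ is a map whose logarithm is a polynomial of degree $\le d$. A *horizontal character* is a continuous homomorphism $\eta:\mathcal G\to\mathbf R$ with $\eta(\Gamma)\subset\mathbf Z$.

A real polynomial $P=\sum P_Ix^I$ is *$(X,M)$-major* if some integer $1\le q\le M$ satisfies $\|qP_I\|_{\mathbf R/\mathbf Z}\le MX^{-|I|}$ for all $I\ne0$.

We use the following known results.

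**(K) Linear forms in prime elements** ([Kai, Theorem 1.1], in its full form for convex regions). Let $\psi_1,\dots,\psi_t$ be nonconstant affine functions on a $k$-vector space $V$, with pairwise non-proportional linear parts. Suppose they are integral on a coset $\mathcal L$ of an $\mathcal O$-lattice. For a bounded convex set $\mathcal K\subset V\otimes_{\mathbf Q}\mathbf R$,
$$\sum_{x\in\mathcal L\cap X\mathcal K}\prod_j\Lambda(\psi_j(x))=|\mathcal L\cap X\mathcal K|\prod_{\mathfrak p}\frac{\Pr_{x\in\mathcal L}[\mathfrak p\nmid\prod_j\psi_j(x)]}{(1-1/\mathrm N\mathfrak p)^t}+o(X^{n\dim V}).$$

**(H) Hecke–Chebotarev equidistribution.** Let $\sigma_L(y)$ be the indicator that $y\mathcal O$ is a prime that splits completely in $L$, and put $\delta=1/[L:L_0]$. For a fixed box $Q$ and a fixed residue class $c+q\mathcal O$,
$$\sum_{y\in XQ\cap(c+q\mathcal O)}\Lambda(y)\big(\sigma_L(y)-\delta\sigma_{L_0}(y)\big)=o(X^n).$$
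This follows from Hecke's equidistribution theorem for the primes of $L$ and of $L_0$, since these two fields have the same norm group in the idèle class group of $k$.

**(I) Relative inverse theorem** ([GTZ], [DK, §5]). Given $s\ge2$ and $C,\epsilon>0$, there are $\epsilon',c>0$ and finitely many types with the following property. Suppose that $f$ and $\nu-1$ are supported in $[CX]$, that $|f|\le\nu$, and that
$$\|\nu-1\|_{2s,X}\le\epsilon',\qquad\|f\|_{s,X}\ge\epsilon.$$
Then $|\sum f\phi|\ge cX^n$ for a nilsequence $\phi$ of one of these types.

The cited statement is for $n=1$. The general case follows by the map $x\mapsto\sum x_iM^{i-1}$ with $M=\lceil5CX\rceil$, which identifies the parallelepipeds in $[CX]$ with those in its image.

**(C) Converse theorem** ([GT1, §11]). For each type there is an $s$ with the following property. If $f$ is supported in $[X]$ and $\sum|f|=O(X^n)$, then $X^{-n}\sum f\phi$ tends to zero with $\|f\|_{s,X}$, uniformly in $\phi$.

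The proof does not depend on $n$. For large $s$, one vertex of the cube $(g(x+\omega\cdot h)\Gamma)_\omega$ is a fixed continuous function of the others. One then applies Stone–Weierstrass and the Gowers–Cauchy–Schwarz inequality.

**(E) Equidistribution** ([GT2, Theorem 8.6], with equal side lengths). Given a type and $\epsilon>0$, there are $M$ and finitely many nontrivial horizontal characters with the following property. If $|\mathbb E_{[X]}\phi-\int\Phi|\ge\epsilon$, then $\eta\circ g$ is $(X,M)$-major for one of these characters $\eta$.

**(V) Vinogradov's lemma** ([MSTT, §2]). Given $j\ge1$ and $\epsilon>0$, there is $M$ with the following property. Suppose that $A\ge M$ and $0<\rho\le1/M$, and that a real polynomial $\theta u^j+(\text{lower terms})$ is within $\rho$ of $\mathbf Z$ for at least $\epsilon A$ integers $|u|\le A$. Then $\|q\theta\|_{\mathbf R/\mathbf Z}\le M\rho A^{-j}$ for some integer $1\le q\le M$.

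**(T) Relative counting lemma** ([CFZ, Theorem 2.17]). Let $R$ run through a sequence of finite sets. For $1\le i\le r$, let $0\le g_i\le\nu_i$ and $0\le\tilde g_i\le1$ be functions of $(u_j)_{j\ne i}\in R^{r-1}$. Suppose that every subproduct of
$$\prod_{i=1}^r\ \prod_{\omega\in\{0,1\}^{r-1}}\nu_i\big((u_j^{\omega_j})_{j\ne i}\big)$$
has mean $1+o(1)$ over $(u_j^0,u_j^1)_j\in R^{2r}$. Suppose also that each $g_i-\tilde g_i$ has Gowers box norm $o(1)$, and hence cut norm $o(1)$. Then $\mathbb E\prod g_i=\mathbb E\prod\tilde g_i+o(1)$.

### 2.2. A bilinear estimate

**Lemma 2.2.** *For nilsequences $\phi$ of a fixed type,*
$$\lim_{w\to\infty}\ \limsup_{X\to\infty}\ \sup_\phi\big|\mathbb E_{[X]}(\Lambda-\Lambda_W)\phi\big|=0.$$

*Proof.* Residue classes not prime to $W$ contribute $o(1)$. For $b$ prime to $W$, put
$$f(\zeta)=(c_W\Lambda(b+W\zeta)-1)1_{[X/W]}(\zeta).$$
Expand $\|f\|_{s,X/W}^{2^s}$ and apply (K). The local factors at $\mathfrak p\mid W$ cancel the powers of $c_W$. The other local factors are $1+O(\mathrm N\mathfrak p^{-2})$. So the alternating sum is $O(1/w)+o(1)$. Now apply (C) to $\zeta\mapsto\phi(b+W\zeta)$ and average over $b$. ∎

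**Lemma 2.3.** *Consider a sequence of data $(A,Y,\alpha,\beta,\phi)$ with $A,Y\to\infty$ and $\phi$ of fixed type. Suppose that $\alpha,\beta$ are real functions supported in $[CA]$ and $[CY]$ respectively, with $|\alpha|,|\beta|\le C\Lambda$ for a fixed $C$. Suppose that $\beta$ has sum $o(Y^n)$ over $YQ\cap(c+q\mathcal O)$, for every fixed box $Q$ and residue class. Then, for every fixed box $Q'$,*
$$\sum_{ay\in AYQ'}\alpha(a)\beta(y)\phi(ay)=o(A^nY^n).$$

*Proof.* We may pass to subsequences. The hypotheses survive if $a/A$ and $y/Y$ are restricted to fixed boxes, and $a,y$ to fixed residue classes.

Cut the ranges of $a/A$ and $y/Y$ into small boxes. The pairs of boxes whose product meets $\partial Q'$ have arbitrarily small total volume, so by (K) they contribute arbitrarily little. It therefore suffices to treat the sum without the condition $ay\in AYQ'$.

We use induction on $\dim\mathcal G$. For constant $\Phi$, the result follows from the hypothesis on $\beta$. Write $g(0)=\kappa\gamma_0$ with $\gamma_0\in\Gamma$ and $\kappa$ bounded, and assume that $\kappa$ converges. Replacing $g$ by $\kappa^{-1}g\gamma_0^{-1}$ and translating $\Phi$, we may assume $g(0)=1$.

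*Case 1: for some nontrivial horizontal character $\eta$, the polynomial $\eta\circ g$ is $(AY,O(1))$-major along a subsequence.*

Rescale $\eta$ so that $\eta(\Gamma)=\mathbf Z$, and choose $\gamma\in\Gamma$ with $\eta(\gamma)=1$. Along a subsequence we can write $\eta\circ g=P_1+P_2$, where the polynomial $z\mapsto P_1(AYz)$ converges, and $P_2$ has coefficients in $q^{-1}\mathbf Z$ that are fixed modulo $\mathbf Z$. Then
$$g=\gamma^{P_1}g_1\gamma^{P_2},$$
where $g_1$ is a polynomial map of bounded degree into $\mathcal G_1=\ker\eta$.

Restrict $a,y$ to classes modulo $q$ and to small boxes. Then $P_2(ay)$ is a constant $\rho$ modulo $\mathbf Z$, and $P_1(ay)$ is as close as we like to a constant $\tau$. So $\phi(ay)$ is uniformly close to
$$\Phi\big(\gamma^{\tau+\rho}\cdot\gamma^{-\rho}g_1(ay)\gamma^\rho\,\Gamma\big).$$
This is a nilsequence of fixed type on $\mathcal G_1/(\Gamma\cap\mathcal G_1)$, and the induction hypothesis applies.

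*Case 2: there is no such $\eta$.*

We may assume $\int\Phi=0$. Two applications of Cauchy–Schwarz bound the fourth power of the normalised sum by a constant times
$$\mathbb E_{a,a',y,y'}\,\Lambda(a)\Lambda(a')\Lambda(y)\Lambda(y')\,\phi(ay)\phi(a'y)\phi(ay')\phi(a'y').$$
In each variable separately, the product of the $\phi$'s is a bounded multiple of a nilsequence of fixed type. By Lemma 2.2, we may replace the four factors $\Lambda$ by $\Lambda_W$, one at a time, with an error whose limit superior tends to $0$ as $w\to\infty$. As $\Lambda_W$ is bounded and periodic, it suffices to prove, for fixed $W$ and $c$, that
$$\mathbb E_{a,a'\in[CA]}\Big|\mathbb E_{y\in[CY],\ y\equiv c\ (W)}\ \phi(ay)\phi(a'y)\Big|^2\longrightarrow0.$$

Suppose this fails. Apply (E) on $(\mathcal G/\Gamma)^2$, in the variable $(y-c)/W$, and use the pigeonhole principle. We obtain fixed horizontal characters $(\eta,\eta')\ne(0,0)$ such that, with $P=\eta\circ g$ and $P'=\eta'\circ g$, the polynomial
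$$y\longmapsto P(ay)+P'(a'y)\tag{2}$$
is $(Y,O(1))$-major for a positive proportion of the pairs $(a,a')$. We may take the same multiplier $q$ for all these pairs. By symmetry, assume $\eta\ne0$.

Fix $a'$ and $a_0$ such that this holds with $a=a_0+u$ for $\gg A$ rational integers $u=O(A)$. Let $|I|=j\ge1$. The coefficient of $y^I$ in (2) is a polynomial in $u$ of the form $P_Iu^j+(\text{lower terms})$. For the above values of $u$, its $q$-th multiple is within $O(Y^{-j})$ of $\mathbf Z$. By (V),
$$\|q_IP_I\|_{\mathbf R/\mathbf Z}\ll(AY)^{-j}$$
for some bounded positive integer $q_I$. Thus $P$ is $(AY,O(1))$-major, contrary to the assumption of Case 2. ∎

### 2.3. Proof of Proposition 2.1

**Step 1: reduction.** Multiply all $x_v$ by one $S$-unit so that they are integral at the finite places of $S$. This preserves (1), by reciprocity. By (1), the ideal $\prod_{v\in S,\,v\nmid\infty}\mathfrak p_v^{v(\ell_i(x_v))}$ has trivial Artin symbol in the Hilbert class field, so it has a generator $s_i$. Put
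$$V=\{(\ell_i(u)/s_i)_i:u\in k^2\}\subset k^r.$$
Choose a small open box $Q_i$ around $\ell_i(x_\infty)/s_i$, with closure in $k_\infty^*$.

Let $w$ be large. Choose $x_0\in\mathcal O^2$ congruent to $x_v$ modulo $W$ at the finite places of $S$, and such that all $\ell_i(x_0)$ are units at the other primes dividing $W$. The hypotheses on $S$ allow this. Then $b_i=\ell_i(x_0)/s_i$ is integral and prime to $W$. By (1) and reciprocity:

$(*)$ *If $y\equiv b_i\pmod W$ and $y$ has the same signs as $Q_i$ at the real places, then $y\mathcal O$ has trivial Artin symbol in $L_0$.*

It suffices to find, for large $w$ and for $X$ large in terms of $w$, a point $\zeta\in V\cap\mathcal O^r$ with $\zeta_i\in XQ_i$, such that each $b_i+W\zeta_i$ is a product of two prime elements split in $L$. Indeed, write $\zeta_i=\ell_i(u)/s_i$. The denominator of $u$ is bounded independently of $w$ and $X$. So $x=x_0+Wu$ is integral, gives the required approximations, and satisfies $\ell_i(x)=s_i(b_i+W\zeta_i)$.

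**Step 2: weights.** Fix a small box $Q_0$ around $1$, with closure in $k_\infty^*$, such that $Q_0Q_0^{-1}$ contains no unit of $\mathcal O$ other than $1$. Let $\mathcal A$ be the set of prime elements $a\in AQ_0$ that are split in $L$ and congruent to $1$ modulo $W$. They generate distinct ideals. For large $w$, every element of $AQ_0\cap(1+W\mathcal O)$ has trivial Artin symbol in $L_0$. So (K) and (H) give
$$h:=\sum_{a\in\mathcal A}\frac1{\mathrm Na}\gg_W\frac1{\log A}.$$

Let $\mathbf 1_i$ be the indicator of $\mathcal O\cap XQ_i$. Define
$$\mu_i(\zeta)=\mathbf 1_i(\zeta)\frac{c_W}h\sum_{\substack{a\in\mathcal A,\ y\in\mathcal O\\ay=b_i+W\zeta}}\Lambda(y),\qquad\nu_i=1+\mu_i-\mathbf 1_i.$$
Define $F_i$ like $\mu_i$, with $\Lambda\sigma_L$ in place of $\Lambda$. Thus $0\le F_i\le\mu_i\le\nu_i$. Call a quantity *negligible* if its absolute value gives $0$ under $\lim_w\limsup_A\limsup_X$.

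**Claim 1.** *Let $V'\subset k^t$, with $t\ge1$, be a fixed subspace on which the coordinates are nonzero and pairwise non-proportional. For any indices $i_1,\dots,i_t$, the quantity*
$$X^{-n\dim V'}\sum_{\zeta\in V'\cap\mathcal O^t}\ \prod_j(\nu_{i_j}-1)(\zeta_j)$$
*is negligible.*

The sum is supported in the convex set $X\prod_jQ_{i_j}$, whose intersection with $V'\otimes\mathbf R$ we may assume nonempty. After expanding, it suffices to show that, for each $J\subset\{1,\dots,t\}$, the mean of $\prod_{j\in J}\mu_{i_j}(\zeta_j)$ on this set differs negligibly from $1$.

Put $z_j=b_{i_j}+W\zeta_j$ and fix $(a_j)\in\mathcal A^J$. Apply (K) to the forms $z_j/a_j$, on the coset where they are integral. As $X\to\infty$, this tuple contributes
$$\Big(\frac{c_W}h\Big)^{|J|}\prod_{\mathfrak p}\frac{\Pr[v_{\mathfrak p}(z_j)=v_{\mathfrak p}(a_j)\text{ for all }j\in J]}{(1-1/\mathrm N\mathfrak p)^{|J|}}.$$
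The primes dividing $W$ cancel $c_W^{|J|}$. For large $w$, the $z_j$ are uniformly distributed and pairwise independent modulo the powers of any other prime $\mathfrak p$. So the factor at such a prime is:

* $1+O(\mathrm N\mathfrak p^{-2})$ if $\mathfrak p$ divides no $a_j$;
* $\mathrm N\mathfrak p^{-1}+O(\mathrm N\mathfrak p^{-2})$ if it divides exactly one;
* $O(\mathrm N\mathfrak p^{-2})$ if it divides several.

A block of $m\ge2$ equal entries, summed over $\mathcal A$, therefore has weight $O(h^{1-m}A^{-n})$, which tends to $0$ as $A\to\infty$. The tuples with distinct entries contribute $1+O(1/w)+o_{A\to\infty}(1)$ in total. This proves Claim 1.

**Claim 2.** *For every $s\ge2$, the norm $\|F_i-\delta\mathbf 1_i\|_{s,X}$ is negligible.*

By Claim 1, all Gowers norms of $\mu_i-\mathbf 1_i=\nu_i-1$ are negligible. So it suffices to treat $f=F_i-\delta\mu_i$, which satisfies $|f|\le\nu_i$. By (I), it is enough to show that $\sum f\phi=o(X^n)$ when $w$ is large and fixed, the type of $\phi$ is fixed, $A\to\infty$, and $X\to\infty$ fast enough.

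By $(*)$,
$$\sum f\phi=\frac{c_W}h\sum_{\substack{a\in\mathcal A,\ y\equiv b_i\ (W)\\ay\in b_i+WXQ_i}}\Lambda(y)\big(\sigma_L(y)-\delta\sigma_{L_0}(y)\big)\,\phi\Big(\frac{ay-b_i}W\Big).$$
Replacing $b_i+WXQ_i$ by $WXQ_i$ costs $O_{W,A}(X^{n-1}\log X)$. Now apply Lemma 2.3 with
$$Y=WX/A,\qquad\alpha=1_{\mathcal A}/h,\qquad\beta=\Lambda\cdot(\sigma_L-\delta\sigma_{L_0})\,1_{[CY]\cap(b_i+W\mathcal O)}.$$
We have $\alpha\ll_W\Lambda$, and the hypothesis on $\beta$ is (H). This proves Claim 2.

**Step 3: counting.** Choose a sequence $(w,A,X)$, with $w\to\infty$ and $X$ large in terms of $w$, along which the finitely many negligible quantities used below tend to zero. Choose a rational prime $p\in[C'X,2C'X]$, with $C'$ a large constant, and put $R=\mathcal O/p$. View $F_i$, $\mathbf 1_i$ and $\nu_i-1$ as functions on $R$.

For each $j$, choose a nonzero $e_j\in V\cap\mathcal O^r$ whose $j$-th coordinate is zero. Its other coordinates are nonzero, so they are units in $R$. Let $\psi_i(u)$ be the $i$-th coordinate of $\sum_ju_je_j$. It depends on exactly the variables $u_j$ with $j\ne i$. We apply (T) to
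$$F_i\circ\psi_i\le\nu_i\circ\psi_i\qquad\text{and}\qquad\delta\mathbf 1_i\circ\psi_i.$$

If a fixed system of linear forms over $\mathcal O$ has image $V'$ over $k$, then for large $p$ its image over $R$ is $(V'\cap\mathcal O^t)/p$. For large $C'$, a tuple with entries in the boxes $XQ_i$ that satisfies the equations of $V'$ modulo $p$ satisfies them exactly.

The forms in the first hypothesis of (T) involve distinct sets of variables, so they are pairwise non-proportional. That hypothesis therefore follows from Claim 1, on writing $\nu_i=1+(\nu_i-1)$. The box norms in the second hypothesis are $O(\|F_i-\delta\mathbf 1_i\|_{r-1,X})$, so Claim 2 applies. Hence
$$\sum_{\zeta\in V\cap\mathcal O^r}\prod_iF_i(\zeta_i)=\delta^r\,\Big|V\cap\mathcal O^r\cap X\prod_iQ_i\Big|+o(X^{2n}).$$
The open set $\prod_iQ_i$ meets $V\otimes\mathbf R$, so the main term is $\gg X^{2n}$. The sum is therefore positive, as Step 1 required. ∎

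## 3. Proof of Theorem B

We follow the fibration method of Harari and of [HW16]. Removing more points if necessary, write $U=\{\ell_1\cdots\ell_r\neq0\}$ with $r\ge3$. Put $Z_U=f^{-1}(U)$.

**Brauer classes.** Let $Z_\eta$ be the generic fibre. Choose a finite set $B\subset\mathrm{Br}(Z_\eta)$ representing the finite group $\mathrm{Br}(Z_\eta)/\mathrm{Br}(k(\mathbf P^1))$.

For a closed point $m\in U$, the fibre $Z_m$ is smooth and geometrically simply connected. So residues along it lie in
$$H^1(Z_m,\mathbf Q/\mathbf Z)=H^1(k(m),\mathbf Q/\mathbf Z).$$
Since $U$ omits a rational point, Faddeev's exact sequence lets us cancel these residues by classes from $\mathrm{Br}(k(\mathbf P^1))$. Thus we may assume $B\subset\mathrm{Br}(Z_U)$. By Harari's specialisation theorem [HW16, Proposition 4.1], $B$ generates $\mathrm{Br}(Z_c)/\mathrm{Br}(k)$ for all $c$ in a Hilbert set $\mathcal H\subset U(k)$.

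By [GHS], $f$ has a section $\sigma$ over $\bar k$. Also $\mathrm{Br}(U_{\bar k})=0$ by Tsen's theorem. Choose a finite Galois extension $L/k$, containing the Hilbert class field, over which $\sigma$ is defined and $\sigma^*B=0$.

**Local data.** Let $(z_v)\in\mathrm{BM}(Z)$ be the point to be approximated, at a finite set of places $S$. We may assume $z_v\in Z_U(k_v)$. Enlarge $S$ so that it satisfies the hypotheses of Proposition 2.1. By spreading out, the Lang–Weil estimate and Hensel's lemma, we may also assume:

$(**)$ *If $v\notin S$, $x\in\mathcal O_v^2$ and all $\ell_i(x)$ are units, then $Z_{[x]}$ has a $k_v$-point at which $B$ vanishes.*

Apply Harari's formal lemma [CTS, Theorem 13.4.3] to $B$ and to the cyclic algebras $(\ell_i/\ell_1,\chi)$, where $\chi$ runs over the characters of $\mathrm{Gal}(L/k)$. After enlarging $S$ and changing $z_v$ at the new places, we have
$$\sum_{v\in S}\mathrm{inv}_v\,\beta(z_v)=0$$
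for all these classes $\beta$. Lift $f(z_v)$ to $x_v\in k_v^2$. The relations for the cyclic algebras say that $\rho=\prod_{v\in S}\mathrm{rec}_v(\ell_i(x_v))$ does not depend on $i$.

We add two kinds of places to $S$.

* By Chebotarev's theorem, there is a new place $v$ whose uniformiser $\pi_v$ satisfies $\mathrm{rec}_v(\pi_v)=\rho^{-1}$. Put $x_v=\pi_vx_v'$, with $x'_v$ as in $(**)$. Now (1) holds.
* By Ekedahl's proof of Hilbert irreducibility [Ek], there are finitely many further places $v$, with vectors $x_v$ as in $(**)$, such that every $c\in U(k)$ close to these $[x_v]$ lies in $\mathcal H$. Adding them preserves (1).

At each added place, choose $z_v$ by $(**)$. Then $\sum_{v\in S}\mathrm{inv}_v\,\beta(z_v)=0$ still holds for $\beta\in B$.

**The fibre.** Proposition 2.1 gives $x\in\mathcal O_S^2$ with $c=[x]\in\mathcal H$. Choose points $z'_v\in Z_c(k_v)$ as follows.

* For $v\in S$, take $z_v'$ close to $z_v$, by the implicit function theorem.
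* If $v\notin S$ divides $\prod_i\ell_i(x)$, then $L$ embeds in $k_v$. Take $z_v'=\sigma(c)$.
* At all other places, use $(**)$.

The classes in $B$ vanish at $z_v'$ for $v\notin S$, and their invariants over $S$ sum to zero. Since $c\in\mathcal H$, we get $(z'_v)\in\mathrm{BM}(Z_c)$. ∎

## 4. A criterion for descent

Let $G$ be a finite étale $k$-group. A **linear family** for $G$ is a $G$-torsor $C\to U$ such that:

* $C$ is geometrically irreducible;
* $U\subset T\times\mathbf P^1$ is the complement of the graphs of finitely many morphisms $T\to\mathbf P^1$, where $T$ is $\mathbf G_m$ or an affine space, possibly a point.

The family is **versal** if, for every field $F\supset k$, every twist of $C_F$ by a $G$-torsor over $F$ has an $F$-point.

**Proposition 4.1.** *Let $C\to U$ be a linear family, and let $Y$ be a smooth quasi-projective rationally connected $G$-variety. Put $Z=(Y\times C)/G$. Then $Z$ is rationally connected, and $\bigcup_{u\in U(k)}\mathrm{BM}(Z_u)$ is dense in $\mathrm{BM}(Z)$.*

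*Proof.* The fibres of $Z\to U$ are twists of $Y$. By [GHS, Corollary 1.3], the variety $Z$ and all fibres of the smooth map $Z\to T$ are rationally connected. In particular, these fibres are geometrically integral.

By [HW24, Theorems 3.5 and 3.6], it follows that $\bigcup_{b\in T(k)}\mathrm{BM}(Z_b)$ is dense in $\mathrm{BM}(Z)$. For $T=\mathbf G_m$, the cited theorem also requires a rational section over $\bar k$. This exists by [GHS], as in [HW24, Lemma 3.9].

Let $Y^c$ be a smooth projective $G$-equivariant compactification of $Y$. For $b\in T(k)$, the variety $Z_b$ is open in $(Y^c\times C_b)/G$, which is smooth and projective over $U_b$. The complement of $U_b$ in $\mathbf P^1$ consists of rational points. Apply Theorem B to a smooth projective model over $\mathbf P^1$. ∎

**Proposition 4.2.** *Suppose that $G$ has a versal linear family. Then (D) holds for $\bar Y=Y_{\bar k}$ whenever $Y\to X$ is a $G$-torsor with $Y$ rationally connected.*

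*Proof.* It suffices to approximate points of $\mathrm{BM}(X)$ using twists of $Y$. For this we may shrink $X$, so assume that $X$ is affine.

The generic fibre of $Z=(Y\times C)/G\to X$ is a twist of $C$, so it has a rational point. After shrinking $X$ again, $Z\to X$ has a section. Hence $\mathrm{BM}(Z)\to\mathrm{BM}(X)$ is surjective. Each map $Z_u\to X$ is a twist of $Y\to X$, so Proposition 4.1 concludes the proof. ∎

## 5. Three versal linear families

**Lemma 5.1.** *Let $D\subset\mathbf P^1\times\mathbf P^1$ be a geometrically irreducible curve, of degree $3$ in $x$ and $2$ in $y$. Suppose that it has singular $k$-points $(x_1,y_1)$ and $(x_2,y_2)$, with $x_1\ne x_2$ and $y_1\ne y_2$. Let $U_0$ be the complement of $D$ and of finitely many horizontal and vertical $k$-lines. Then a dense open subset of $U_0$ is isomorphic to the complement of finitely many graphs in $\mathbf G_m\times\mathbf P^1$.*

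*Proof.* Move the two points to $(0,0)$ and $(\infty,\infty)$ by Möbius transformations of the factors. Every monomial $x^iy^j$ in the equation then satisfies $i+j\ge2$ and $(3-i)+(2-j)\ge2$. So the equation is $q_2+q_3=0$, with $q_d$ homogeneous of degree $d$. These two forms are coprime, by irreducibility.

On $\mathbf G_m^2$, use the coordinates $\lambda=y/x$ and $x$. Then $D$ is the graph $x=-q_2(1,\lambda)/q_3(1,\lambda)$. The lines are graphs $x=\text{const}$ or $x=\text{const}/\lambda$. Finally, remove the graphs $x=0$ and $x=\infty$. ∎

Put $p=5x^2-45x+108$. It satisfies the identity
$$p^2=x^3(x-5)^2-(x-9)^3(x-4)^2.$$
We use three curves.

| Equation | Discriminant in $y$ | Singular points |
|---|---|---|
| $D_1=(x-9)(x-4)y^2+2py-(x-9)^2(x-4)$ | $4x^3(x-5)^2$ | $(0,-3),\ (5,2)$ |
| $D_2=x(x-5)y^2-2py+x^2(x-5)$ | $-4(x-9)^3(x-4)^2$ | $(9,3),\ (4,-2)$ |
| $D_3=x^3y^2+(x^3+16x^2+63x+54)y-(x+10)$ | $(x+9)^3(x+2)^2(x+1)$ | $(-9,\frac1{27}),\ (-2,-1)$ |

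In each row, the coefficients are coprime and the discriminant is not a square in $\bar k(x)$. So the curve is geometrically irreducible. The listed points are the double roots in $y$ above the multiple roots of the discriminant, so they are singular. Thus Lemma 5.1 applies to all three curves.

### 5.1. The group $S_5$

Let $\Sigma\subset\mathbf P^4$ be the Clebsch cubic surface $\sum t_i=\sum t_i^3=0$. Hermite's theorem on quintic equations (see [Kr]) says that every twist of $\Sigma$ by an $S_5$-torsor has a rational point. A smooth cubic surface with a rational point is unirational [Ko]. So rational points are Zariski dense on every twist.

On $\Sigma$, write $\prod_i(t-t_i)=t^5+at^3+bt+c$. The quotient of $\{a\ne0\}$ by $S_5$ is the affine plane with coordinates
$$x=9-20b/a^2,\qquad s=6250c^2/a^5.$$
The discriminant of the quintic is
$$3125c^4+(108a^5-900a^3b+2000ab^2)c^2+16b^3(a^2-4b)^2=\frac{a^{10}\Delta}{12500},$$
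where
$$\Delta=s^2+2ps-(x-9)^3(x-4)^2=(s+p)^2-x^3(x-5)^2.$$

Suppose $ac\ne0$. If a permutation multiplies the vector $(t_i)$ by $\mu$, then $\mu^2=\mu^5=1$, so $\mu=1$. Hence $\Sigma\to\Sigma/S_5$ is a torsor over $\{s\Delta\ne0\}$.

Substituting $s=(x-9)(x-4)y$ gives $\Delta=(x-9)(x-4)D_1$. By Lemma 5.1, a dense open subset of $\Sigma$ is a linear family for $S_5$. It is versal, by the density of rational points on the twists.

### 5.2. The group $A_5$

Let $\chi:\mathrm{Gal}(\bar k/k)\to\{1,(12)\}\subset S_5$ be the character of $k(\sqrt5)/k$. Let $G$ be the twist of $A_5$ by $\chi$, acting on the twisted surface $\Sigma^\chi$. The outer Galois action on $G$ is the one in (c).

The group $A_5$ acts freely on the open subset $\{ac\ne0,\ x\ne0,5\}$ of $\Sigma$. Indeed, a nontrivial even stabiliser forces a triple root or two double roots. The discriminant then vanishes to order at least two. But the curve $\Delta=0$ is smooth away from $x=0,5$.

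The quotient by $A_5$ is obtained by adjoining $\sqrt{\Delta/12500}$. Since $12500=5\cdot50^2$, twisting by $\chi$ gives a $G$-torsor over the surface
$$z^2=\Delta,\qquad s\,x(x-5)\ne0.$$
Introduce $y$ by
$$s+p+z=x(x-5)y,\qquad s+p-z=x^2(x-5)/y.$$
Then $2s=D_2/y$, and the surface becomes $\{(x,y):x(x-5)yD_2\ne0\}$. Lemma 5.1 gives a linear family for $G$. It is versal, because twists of $\Sigma^\chi$ by $G$-torsors are twists of $\Sigma$ by $S_5$-torsors.

### 5.3. The group $\mathrm{PSL}_2(\mathbf F_7)$

Let $G\subset\mathrm{SL}_3$ be the stabiliser of Klein's quartic form $f=t_1^3t_2+t_2^3t_3+t_3^3t_1$. Then $G(\bar k)\simeq\mathrm{PSL}_2(\mathbf F_7)$. The Galois group acts on $\mathrm{diag}(\zeta_7^4,\zeta_7^2,\zeta_7)$ through the cyclotomic character. So a Galois element exchanges the two classes of elements of order $7$ exactly when it moves $\sqrt{-7}$. The outer action is therefore the one in (d).

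By Klein's invariant theory (see [We]), the invariant ring is $k[f,h,c]\oplus j\,k[f,h,c]$, where $h,c,j$ are defined over $\mathbf Q$ and have degrees $6,14,21$. The invariant $j$ is proportional to the Jacobian of $(f,h,c)$, and
$$\begin{aligned}j^2={}&c^3-88f^2hc^2+(1008fh^4+1088f^4h^2-256f^7)c\\&+1728h^7-60032f^3h^5+22016f^6h^3-2048f^9h.\end{aligned}$$

The action on $\{fhj\ne0\}\subset\mathbf P^2$ is free. Indeed, if $g$ multiplies such a vector by $\mu$, then $\mu^4=\mu^{21}=1$, so $\mu=1$. The invariant map $(f,h,c)$ is étale at that vector, which forces $g=1$.

The quotient of $\{fh\ne0\}$ is $\mathbf G_m\times\mathbf A^1$, with coordinates $y=h^2/(4f^3)$ and $v=c/(8f^2h)$. The relation becomes
$$\frac{j^2}{2048f^9h}=54y^3+(63v-469)y^2+(v^3-11v^2+17v+43)y-(v+1).$$
Substituting $v=9+x(y+1)$ turns the right side into $(y+1)^2D_3$. Lemma 5.1 gives a linear family. It is versal because every twist of $\mathbf P^2$ by a $G$-torsor is again $\mathbf P^2$, by Hilbert's Theorem 90.

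## 6. Proofs of the main results

### Proof of Theorem A

The inclusion $\supset$ in (D) follows from functoriality. We prove the other inclusion.

*Suppose that $\bar G$ itself is as in (b), (c) or (d).* Its centre is trivial, so
$$\Pi=\mathrm{Aut}(\bar G)\times_{\mathrm{Out}(\bar G)}\mathrm{Gal}(\bar k/k).$$
The Galois action on the corresponding group $G$ of §5 lifts the given outer action, and hence splits $\Pi\to\mathrm{Gal}(\bar k/k)$. By [HW24, Propositions 2.3 and 2.4], there is a $G$-torsor of type $\bar Y$. Proposition 4.2 gives (D).

*Suppose that $\bar G$ is abelian.* This is Demeio's case, and we recall the deduction. By [HW24, §3.2], every point of $\mathrm{BM}(X)$ can be approximated by the image of a point of $\mathrm{BM}(Z)$, where $Z=Y\times^GT$. Here $Y$ is a torsor of type $\bar Y$, and $1\to G\to T\to Q\to1$ is exact, with $T$ a torus and $Q$ a quasi-trivial torus. For $q\in Q(k)$, the fibre $Z_q$ is a torsor of type $\bar Y$.

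The map $Z\to Q$ is smooth and $T$-equivariant, with rationally connected fibres. For such maps, [De, Theorem 1.4] states that $\bigcup_q\mathrm{BM}(Z_q)$ is dense in $\mathrm{BM}(Z)$, with archimedean points replaced by their connected components. At an archimedean place, $Z_q(k_v)\to X(k_v)$ is a finite covering of its image, which is a union of components, and Brauer classes are locally constant. So path lifting restores full approximation at these places.

*General case.* Refine the solvable quotients by their derived series, and use induction on the length $m$ of the chain, as in [HW24, §3.3]. The quotient $\bar Y'=\bar Y/G_{m-1}$ is a rationally connected descent type covered by the cases above.

For any torsor $Y'\to X$ of type $\bar Y'$, the scheme $\bar Y$ is a descent type on $Y'$ with group $G_{m-1}$. This group is admissible, with a chain of length $m-1$, because $\mathrm{Aut}(\bar Y/Y')\subset\Pi$. A torsor of type $\bar Y$ over $Y'$ is also one over $X$. Combining (D) for $\bar Y'$ over $X$ with (D) for $\bar Y$ over each $Y'$ proves the theorem. ∎

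### Proof of the Corollary

Let $X$ be a homogeneous space of a connected linear group $M$, with geometric stabiliser $H$. By [HW24, Lemmas 4.9 and 4.10], whose proofs do not use supersolvability, $M_{\bar k}/H^0$ is a descent type with group $\pi_0(H)$. Moreover, the torsors of this type are homogeneous spaces of $M$ with connected stabilisers. They satisfy Colliot-Thélène's conjecture by Borovoi's theorem [Bo]. Apply Theorem A. ∎

### Proof of Theorem C

Suppose first that $G=\prod_iG_i$, where each $G_i$ has a linear family $C_i$ over $k$ with a $k((\epsilon))$-point. Embed $E$ in $\mathrm{SL}_m(k)$ and put
$$Z=\Big(\mathrm{SL}_m\times\prod_iC_i\Big)\Big/E=\Big((\mathrm{SL}_m/N)\times\prod_iC_i\Big)\Big/G.$$
Apply Proposition 4.1 to one factor at a time. It shows that $\mathrm{BM}(Z)$ is approximated by the Brauer–Manin sets of fibres that are twists of $\mathrm{SL}_m/N$. These are homogeneous spaces of $\mathrm{SL}_m$ with solvable geometric stabiliser. By the Corollary, $Z(k)$ is dense in $\mathrm{BM}(Z)$.

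As $Z$ has a $k((\epsilon))$-point, a smooth compactification of $Z$ has a $k$-point. So $\mathrm{BM}(Z)$ is nonempty and open. Thus $Z$ has rational points and satisfies weak approximation outside a finite set of places. By [Ek], Hilbert's irreducibility theorem holds on $Z$. The irreducible $E$-torsor $\mathrm{SL}_m\times\prod_iC_i\to Z$ therefore has a connected fibre over a rational point. This fibre is the required Galois extension.

It remains to supply the families.

(1) For $S_d$, take $T=\mathbf A^{d-1}$ and
$$P_a(x)=d\int_0^x\prod_{i=1}^{d-1}(\xi-a_i)\,\mathrm d\xi,\qquad U=\{(a,t):t\ne\infty,\ t\ne P_a(a_i)\text{ for all }i\}.$$
Let $C$ parametrise the orderings of the roots of $P_a-t$. (Kedlaya used such polynomials to construct squarefree discriminants, and Kim and König [KK] used covers with rational branch points to prescribe decomposition groups.)

For general $a$, the critical values are distinct. The geometric monodromy group is then transitive and generated by transpositions, so it is $S_d$. Hence $C$ is geometrically irreducible.

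The polynomial $\prod_{i=1}^d(x-\epsilon^i)$ and its derivative both split over $k((\epsilon))$, since all segments of their Newton polygons have length one. This gives a $k((\epsilon))$-point of $C$.

(2) By Riemann's existence theorem, there is a connected branched $G$-cover of $\mathbf P^1_{\bar{\mathbf Q}}$. Let $k_G$ be a number field over which the cover, its $G$-action, each branch point, and one point of the unramified locus of the cover are defined. Over any $k\supset k_G$, this gives a linear family with a rational point, with $T$ a point. ∎
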